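\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vk}{\boldsymbol{\kappa}}

\title{Inequalities between the length deficit and the curvature of networks,
and exponential convergence of the network flow%
\footnote{2020 Mathematics Subject Classification: 53E10, 35B40, 35R02, 53A04}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the length deficit of a network of curves by the integral of its squared curvature.
For plane networks with $120^\circ$ junctions the constant is optimal and independent of the number of edges.
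It follows that every global solution of the planar network flow converges exponentially,
even if edges collapse or the topology changes infinitely often.
This answers a question of Mantegazza, Novaga, Pluda and Schulze, and gives the optimal rate.
For smooth solutions we determine the limit from the initial data.
Exponential convergence is also proved in every codimension when the number of edges stays bounded.
\\[0.3cm]
{\it Keywords}: network flow, Steiner network, length deficit, exponential convergence
\end{abstract}

\section{Introduction}

Let $M$ be $\R^d$ or a flat torus $\R^d/\Lambda$, and let $P\subset M$ be a finite, possibly empty, set.
By a {\it network} we mean a continuous map $f$ from a finite graph $G$ to $M$ with the following properties.
On each edge, $f$ is a $W^{2,2}$ curve parametrized by arc length,
with unit tangent $\tau=f'$ and curvature vector $\vk=f''$.
Each vertex is either an {\it end}, which has order one and is mapped into $P$,
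or a {\it junction}, where the outgoing unit tangents add up to zero.
The graph may be disconnected, and $f$ need not be injective.
The network is {\it regular} if all junctions have order three, so that all their angles are $120^\circ$.

Integration by parts gives
\begin{equation}
\int_G \tau\cdot X'\,ds=-\int_G\vk\cdot X\,ds
\label{fv}
\end{equation}
for every Lipschitz map $X:G\to\R^d$ which vanishes at the ends.
We write $L$ for the total length and consider the scale invariant quantity
\[
I_0=L\int_G|\vk|^2ds\geq\Bigl(\int_G|\vk|\,ds\Bigr)^2 .
\]
It vanishes exactly for the critical points of $L$.
Our aim is to control by $I_0$ the distance from $L$ to a finite set of values.
We shall assume neither that the network is close to a given one,
nor that the lengths of its edges are bounded below.

Let $d=2$ and identify $\R^2$ with $\C$.
The signed curvature $\kappa$ is defined by $\tau'=i\kappa\tau$.
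We call a network {\it hexagonal} if all angles at its junctions are multiples of $60^\circ$,
that is, if $\tau^6$ is continuous on $G$.
Regular networks are hexagonal.
A connected hexagonal network is {\it untwisted} if a sixth root of unity $\epsilon_e$
can be assigned to each oriented edge $e$ so that the function
\[
u=\overline{\epsilon_e}\,\tau\quad\text{on } e
\]
is continuous on $G$.
In that case we put
\[
Z=\int_G u\,ds,\qquad I_{-1}=1-\frac{|Z|^2}{L^2},
\]
and call $I_{-1}$ the {\it length deficit}.
As we shall see, $Z$ depends only on the ends and on combinatorial data.
Since $|u|=1$ and $|u'|=|\kappa|$, we have
\begin{equation}
\Bigl|u-\frac ZL\Bigr|\leq I_0^{\frac12},
\qquad
0\leq I_{-1}=\frac1L\int_G\Bigl|u-\frac ZL\Bigr|^2ds\leq I_0 .
\label{crude}
\end{equation}
The constant in the last inequality determines a rate of convergence, so we want the best one.
Theorem \ref{sharp} gives it:
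\[
I_{-1}\leq\frac{I_0}{\pi^2}.
\]

For other junctions, or for $d\geq3$, the function $u$ is not available.
In Section 3 we use convexity instead, and obtain an inequality of the same form
with a constant that depends on the number of edges (Theorem \ref{general}).
There we also prove an interpolation inequality for the curvature
which remains valid as edges become short (Theorem \ref{interp}).

Section 4 concerns the motion of networks by curvature.
Mantegazza, Novaga, Pluda and Schulze \cite[Problem 13.12]{MNPS} ask whether a solution
which exists for all time, passing through its singularities, converges as $t\to\infty$.
Theorem \ref{weak} shows that it does.
Unless the network disappears in finite time, its distance from the limit is at most
\[
C\exp\Bigl(-\frac{\pi^2t}{L_\infty^2}\Bigr),
\]
where $L_\infty$ is the limit of the length, and the number $\pi^2$ is optimal.
Theorem \ref{smooth} identifies the limit of a smooth solution
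as the unique solution of a finite system of equations built from the initial network.

\section{Preliminaries}

In this section $d=2$ and all networks are hexagonal.
The initial and terminal vertices of an oriented edge $e$ are denoted by $e^-$ and $e^+$.
Reversing $e$ changes the signs of $\tau$, $\kappa$ and $\epsilon_e$, and leaves $u$ unchanged.
Cycles of $G$ are understood to be simple and oriented.
The continuation of the tangent angle across junctions was used for the network flow
by Ilmanen, Neves and Schulze \cite{INS}.

\begin{lem}\label{untw}
For every cycle $\Gamma$ of $G$ we have $\int_\Gamma\kappa\,ds\in\frac\pi3\Z$.
If $G$ is connected and all these integrals vanish, then the network is untwisted.
They do vanish if $I_0<\pi^2/9$.
\end{lem}

\begin{proof}
The function $\tau^6$ is continuous and $(\tau^6)'=6i\kappa\tau^6$.
Hence $\exp(6i\int_\Gamma\kappa\,ds)=1$.
If all the integrals vanish, there is a continuous $\varphi:G\to\R$ with $\varphi'=\kappa$.
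After adding a constant we have $e^{6i\varphi}=\tau^6$, and we can take $u=e^{i\varphi}$.
The last claim follows from $\int_G|\kappa|\,ds\leq I_0^{1/2}$.
\end{proof}

From here to the end of the proof of Theorem \ref{sharp}, the network is connected and untwisted.

\begin{lem}\label{flux}
If $g$ is a complex function on the vertices which vanishes at the ends, then
\begin{equation}
\sum_e\overline{\epsilon_e}\,\bigl(g(e^+)-g(e^-)\bigr)=0 .
\label{div}
\end{equation}
If $M=\C$, then
\begin{equation}
Z=\sum_{\text{\rm ends }v}\overline{\epsilon_{e(v)}}\,f(v),
\label{maxwell}
\end{equation}
where $e(v)$ is the edge at $v$, oriented towards $v$.
\end{lem}

\begin{proof}
At a junction $v$, with all edges oriented outwards,
$\sum\epsilon_e=\overline{u(v)}\sum\tau=0$.
Thus the values of $g$ at junctions do not contribute to the sum in \eqref{div}.
The same observation applied to
$Z=\sum_e\overline{\epsilon_e}(f(e^+)-f(e^-))$ gives \eqref{maxwell}.
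\end{proof}

For a network of segments $L=|Z|$, and \eqref{maxwell} is Maxwell's formula for the length of a Steiner tree \cite{GP}.
Coefficients in the lattice $\Z[e^{i\pi/3}]$ also appear in the calibrations of \cite{PP2}.
The discreteness of this lattice has the following consequence.

\begin{prop}\label{finite}
For networks with $L\leq L_0$, the number $Z$ belongs to a finite set which depends only on $M$, $P$ and $L_0$.
\end{prop}

\begin{proof}
For a complex $1$-form $\alpha$ on $M$ put
$m(\alpha)=\sum_e\overline{\epsilon_e}\int_e f^*\alpha$, so that $Z=m(dz)$.
Let $\psi:M\to\R/\Z$ be a smooth map which vanishes on $P$ and has bounded differential.
Choose real numbers $g(v)\equiv\psi(f(v))$ modulo $1$, with $g=0$ at the ends.
Then $\int_ef^*d\psi-g(e^+)+g(e^-)$ is an integer, and \eqref{div} shows that
\[
m(d\psi)\in\Z[e^{i\pi/3}] .
\]
Since $|m(d\psi)|\leq L_0\sup|d\psi|$, there are only finitely many possible values of $m(d\psi)$.

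Let $p_1,\dots,p_N\in\C$ represent the points of $P$.
Take real functions $\rho_k\in C_c^\infty(M)$ with $\rho_k(p_j)=\delta_{jk}$.
The map $h(z)=z-\sum_k\rho_k(z)p_k$ sends $M$ to $M$ and $P$ to $0$, and
\[
Z=\sum_kp_k\,m(d\rho_k)+m(dh).
\]
The first paragraph applies to each $\rho_k$, taken modulo $1$.
If $M=\C$, then $m(dh)=0$ by \eqref{div}.
If $M$ is a torus and $\omega_1,\omega_2$ is a basis of $\Lambda$,
then $h=\omega_1\psi_1+\omega_2\psi_2$ with maps $\psi_j:M\to\R/\Z$ vanishing on $P$,
and the first paragraph applies again.
\end{proof}

Every connected graph has a closed walk which traverses each edge exactly once in each direction.
Reading $u$ along such a walk, we obtain a $W^{1,2}$ function $U:\R/2L\Z\to\C$.
Let
\[
U(s)=\sum_{k\in\Z}c_k\exp\Bigl(\frac{\pi iks}{L}\Bigr)
\]
be its Fourier series.
Doubling the edges in this way is the device by which Kurasov and Naboko \cite{KN}
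prove Nicaise's bound \cite{Ni} for the spectral gap of a metric graph.

\begin{lem}\label{fourier}
The coefficients satisfy
\[
\sum_{k\neq0}|c_k|^2=I_{-1},\qquad
\sum_{k\in\Z}k|c_k|^2=0,\qquad
\sum_{k\in\Z}k^2|c_k|^2=\frac{I_0}{\pi^2}.
\]
\end{lem}

\begin{proof}
The first formula follows from $c_0=Z/L$ and $|U|=1$.
Along the walk $\overline UU'=i\kappa$.
The two passages through an edge cancel in the integral of this function, which gives the second formula.
The third is Parseval's identity for $U'$, because $\int_0^{2L}|U'|^2ds=2I_0/L$.
\end{proof}

\begin{thm}\label{sharp}
Every connected untwisted network satisfies
\[
I_{-1}\leq\frac{I_0}{\pi^2}.
\]
The inequality is strict unless $\kappa\equiv0$, and the constant cannot be lowered.
\end{thm}

\begin{proof}
By Lemma \ref{fourier},
\[
\frac{I_0}{\pi^2}-I_{-1}=\sum_{k\neq0}(k^2-1)|c_k|^2\geq0 .
\]
For the case of equality we argue as Nagasawa and Nakamura \cite{NN} do for closed curves.
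Only $c_{-1}$, $c_0$, $c_1$ can be non-zero.
The second Fourier coefficient of $|U|^2\equiv1$ gives $c_1\overline{c_{-1}}=0$,
and Lemma \ref{fourier} gives $|c_1|=|c_{-1}|$.
Hence $U$ is constant.

Finally, a single arc with $\tau=\exp(i\varepsilon\cos(\pi s/L))$ has
$I_0=\pi^2\varepsilon^2/2$ and $I_{-1}=\varepsilon^2/2+O(\varepsilon^4)$.
\end{proof}

Given a finite set $S\subset[0,\infty)$ containing $0$,
we write $[L]$ for the largest element of $S$ which does not exceed $L$.

\begin{cor}\label{hex}
There is such a set $S$, depending only on $M$, $P$ and $L_0$, for which every hexagonal network
with $0<L\leq L_0$, connected or not, satisfies
\[
I_0\geq\pi^2\min\Bigl\{\frac19,\ 1-\frac{[L]^2}{L^2}\Bigr\}.
\]
\end{cor}

\begin{proof}
Let $S$ consist of $0$ and all sums $|Z_1|+\dots+|Z_q|\leq L_0$
with $Z_j$ in the set of Proposition \ref{finite}.
The non-zero summands are bounded below, so $S$ is finite.
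Suppose that $I_0<\pi^2/9$.
The value of $I_0$ for a component is at most its value for the whole network.
Hence each component is untwisted, and by Theorem \ref{sharp} its length $L_j$ and its number $Z_j$ satisfy
$L_j\geq|Z_j|\geq L_j(1-I_0/\pi^2)^{1/2}$.
Summing over $j$ we get
\[
[L]\geq\sum_j|Z_j|\geq L\Bigl(1-\frac{I_0}{\pi^2}\Bigr)^{\frac12}. \qedhere
\]
\end{proof}

\section{Further inequalities}

We first allow any dimension $d$ and arbitrary junctions.
We use Hoffman's theorem \cite{Ho} in the following form.
If $\mathcal A$ is an affine subspace of a Euclidean space and $R$ is a convex polyhedron which meets it,
then there is a constant $C$ such that
\[
\operatorname{dist}(a,\mathcal A\cap R)\leq C\operatorname{dist}(a,R)
\quad\text{for all }a\in\mathcal A .
\]
Error bounds of this kind for sums of norms are known in convex optimization; see \cite{Ts}.

\begin{thm}\label{general}
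Given $M$, $P$, $L_0$ and $n$, there are $\beta>0$ and a finite set $S\ni0$
such that every network with at most $n$ edges and $0<L\leq L_0$ satisfies
\[
I_0\geq\beta\Bigl(1-\frac{[L]^2}{L^2}\Bigr).
\]
\end{thm}

\begin{proof}
Let $x_v\in\R^d$ represent $f(v)$; on a torus we take it in a fixed bounded fundamental domain.
Let $L_e$ be the length of the edge $e$. Its chord is
\[
a_e=\int_e\tau\,ds=x_{e^+}-x_{e^-}+\omega_e ,
\]
where $\omega_e=0$ if $M=\R^d$, and $\omega_e$ lies in a bounded part of $\Lambda$ otherwise.
There are finitely many possibilities for the graph, the positions of its ends, and the $\omega_e$.
It therefore suffices to fix these data and to find $\ell$ and $C$, depending only on them, such that
\begin{equation}
0\leq L-\ell\leq CLI_0 .
\label{goal}
\end{equation}
Indeed, we then let $S$ consist of $0$ and the numbers $\ell$, and use $1-[L]^2/L^2\leq2(L-\ell)/L$.

Let $\mathcal A$ be the affine space of all families $b=(y_{e^+}-y_{e^-}+\omega_e)_e$,
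where $y_v=x_v$ at the ends and $y_v$ is arbitrary at the junctions.
Let $\ell$ be the minimum of $\sum_e|b_e|$ on $\mathcal A$.
Since $a\in\mathcal A$, we have $L\geq\sum_e|a_e|\geq\ell$.
At a minimum point the convex function $\sum_e|b_e|$ has a subgradient normal to $\mathcal A$.
Thus there are vectors $\xi_e$ with $|\xi_e|\leq1$ such that
$\sum_e\xi_e\cdot b_e=\ell$ for all $b\in\mathcal A$.

Put $R_e=\{z\in\R^d:\xi_e\cdot z=|z|\}$.
This is a ray if $|\xi_e|=1$, and it is $\{0\}$ otherwise.
In both cases
\[
\operatorname{dist}(z,R_e)^2\leq C|z|\,(|z|-\xi_e\cdot z)\quad\text{for } z\in\R^d ,
\]
with $C=2$ and $C=(1-|\xi_e|)^{-1}$ respectively.
The set of minimum points is $\mathcal A\cap\prod_eR_e$.
By Hoffman's theorem it contains a point $b$ with
\begin{equation}
\sum_e|a_e-b_e|^2\leq CL\sum_e(|a_e|-\xi_e\cdot a_e)\leq CL(L-\ell).
\label{close}
\end{equation}

Let $(y_v)$ correspond to $b$.
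Define $X:G\to\R^d$ by $X(v)=x_v-y_v$ at the vertices and $X'=\tau-b_e/L_e$ on $e$.
These conditions are compatible, and $X$ vanishes at the ends.
On a component without ends we translate the $y_v$ so that $X$ vanishes at one vertex.
Since
\[
\int_e\Bigl|\tau-\frac{a_e}{L_e}\Bigr|^2ds=L_e-\frac{|a_e|^2}{L_e}\leq2(L_e-|a_e|),
\]
it follows from \eqref{close} that
\[
\sup|X|\leq\int_G|X'|\,ds\leq C\{L(L-\ell)\}^{\frac12}.
\]
Now $|a_e|\leq L_e$ and $\sum_e|b_e|=\ell$, so \eqref{fv} yields
\[
L-\ell\leq L-\sum_e\frac{a_e\cdot b_e}{L_e}
=\int_G\tau\cdot X'ds
\leq I_0^{\frac12}\sup|X|
\leq C\{I_0L(L-\ell)\}^{\frac12}.
\]
This proves \eqref{goal}.
\end{proof}

We return to the plane, and set $I_1=L^3\int_G(\kappa')^2ds$.
The Gagliardo--Nirenberg inequality on a single edge degenerates when that edge becomes short.
The next theorem replaces it.

\begin{thm}\label{interp}
Consider a connected regular plane network with smooth edges and $n$ junctions.
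Suppose that $\kappa=0$ at the ends, that the three outgoing curvatures add up to zero at each junction,
and that $\int_\Gamma\kappa\,ds=0$ for every cycle $\Gamma$.
Then
\[
I_0\leq\frac{I_1}{\pi^2},\qquad
L^2\max\kappa^2\leq2\cdot4^n\,I_0^{\frac12}I_1^{\frac12}.
\]
\end{thm}

\begin{proof}
Let $\varphi$ be the continuous function on $G$ with $\varphi'=\kappa$ and mean value zero.
Wirtinger's inequality on the closed walk of length $2L$ gives
$\|\varphi\|_{L^2}\leq\frac L\pi\|\kappa\|_{L^2}$.
By the conditions at the vertices,
\[
\int_G\kappa^2ds=-\int_G\varphi\kappa'ds\leq\frac L\pi\|\kappa\|_{L^2}\|\kappa'\|_{L^2},
\]
which is the first inequality.

Suppose that $K=\max|\kappa|>0$.
Start where this maximum is attained, and walk in the direction for which $\kappa=K$, stopping as soon as $\kappa=0$.
If we arrive at a vertex with $\kappa=b>0$, then it is a junction,
and the outgoing curvatures of the other two edges add up to $b$.
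We continue along an edge which starts with $\kappa\geq b/2$.
Since $\varphi$ increases strictly, no point is visited twice.
Hence the walk stops after passing at most $n$ junctions.
At each of them $\kappa^2$ is divided by at most $4$.
Therefore $K^2\leq4^n\int_G|(\kappa^2)'|\,ds$, and the second inequality follows.
\end{proof}

\section{Applications to the network flow}

The network flow moves a regular network with fixed ends by
\begin{equation}
(\partial_tf)^\perp=\vk .
\label{flow}
\end{equation}
Kinderlehrer and Liu \cite{KL} proved global existence and convergence for triods close to a Steiner configuration.
Triods whose edges do not collapse were treated in \cite{MNT,MMN}.
In general, edges and regions may vanish in finite time,
and the flow is restarted with a different graph \cite{INS}.
For the resulting ``extended'' flows, convergence along a subsequence of times,
to a possibly degenerate network of segments, is studied in \cite[Section 13]{MNPS}.
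Pluda and Pozzetta \cite{PP1} established a {\L}ojasiewicz--Simon inequality near a regular network of segments.
They deduced full convergence when the flow is eventually smooth and a subsequential limit has no collapsed edge.
They also constructed a smooth global solution in which an edge collapses as $t\to\infty$.
Convergence without these two assumptions is the question asked in \cite{MNPS}.

As in that question, we take a global solution as given.
The passage from a deficit inequality to exponential decay follows the treatment of closed curves in \cite{NN},
and the estimate of the distance travelled is the usual argument of {\L}ojasiewicz.

\subsection{Flows with changes of topology}

By a {\it global solution} we mean a family $(\mu_t)_{t\geq0}$ of finite measures on $M$ with two properties.
For almost every $t$, the measure $\mu_t$ is the length measure $f_*ds$ of a network, possibly empty.
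Moreover, Brakke's inequality
\begin{equation}
\mu_{t_2}(\phi)-\mu_{t_1}(\phi)\leq
\int_{t_1}^{t_2}\!\!\int_G\bigl(-\phi|\vk|^2+\nabla\phi\cdot\vk\bigr)ds\,dt
\label{brakke}
\end{equation}
holds for all $0\leq t_1<t_2$ and all bounded $C^1$ functions $\phi\geq0$ with bounded gradient.
The graph may depend on $t$ in any way.

A smooth solution of \eqref{flow} satisfies \eqref{brakke} with equality,
because the tangential terms cancel at the junctions.
Hence \eqref{brakke} holds for any concatenation of smooth solutions
in which no length is created at the singular times.
This includes the extended flows of \cite{MNPS} that exist for all time.

We consider two cases.
\begin{itemize}
\item[(H)] $d=2$, and the network is hexagonal for almost every $t$.
\item[(B)] $d$ is arbitrary, and the network has at most $n$ edges for almost every $t$.
\end{itemize}
Every flow of regular plane networks belongs to (H).
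The junctions allowed in (H) also include all those which occur, at almost every time,
in the Brakke flows of Kim and Tonegawa \cite{KT}.
Put $L(t)=\mu_t(M)$.
In case (H) let $\beta=\pi^2$ and take $S$ from Corollary \ref{hex}.
In case (B) take $\beta$ and $S$ from Theorem \ref{general}.
In both cases $L_0=L(0)$.
We compare measures by the bounded Lipschitz distance
\[
\|\mu-\mu'\|=\sup\{|\mu(\phi)-\mu'(\phi)|:\phi\in C^1(M),\ |\phi|\leq1,\ |\nabla\phi|\leq1\},
\]
for which the finite non-negative measures form a complete metric space.

\begin{thm}\label{weak}
For a global solution satisfying {\rm (H)} or {\rm (B)}, the following statements are true.
\begin{itemize}
\item[{\rm (1)}] For all $0\leq t_1<t_2$,
\[
\|\mu_{t_2}-\mu_{t_1}\|\leq C_0\bigl(L(t_1)-L(t_2)\bigr)^{\frac12},
\]
where $C_0$ depends only on $M$, $P$, $L(0)$ and, in case {\rm (B)}, on $n$.
\item[{\rm (2)}] The limit $L_\infty$ of $L(t)$ belongs to $S$.
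If $L_\infty=0$, then $\mu_t=0$ for all large $t$.
\item[{\rm (3)}] If $L_\infty>0$, there are a measure $\mu_\infty$ and a constant $C$ such that
\[
0\leq L(t)-L_\infty\leq Ce^{-2\lambda t},\qquad
\|\mu_t-\mu_\infty\|\leq Ce^{-\lambda t},\qquad
\lambda=\frac{\beta}{L_\infty^2}.
\]
\item[{\rm (4)}] We have $\mu_\infty(P)=0$.
In $M\setminus P$, the measure $\mu_\infty$ is the length measure of a stationary, locally finite
union of segments with integer multiplicities.
\end{itemize}
\end{thm}

\begin{proof}
Taking $\phi=1$ in \eqref{brakke}, we see that $L$ is non-increasing.
For almost every $t$ with $L(t)>0$ we have
\begin{equation}
-L\frac{dL}{dt}\geq I_0\geq\beta\min\Bigl\{\frac19,\ 1-\frac{[L]^2}{L^2}\Bigr\}.
\label{basic}
\end{equation}
The function $L$ may have jumps.
They cause no difficulty, since the decrease of a non-increasing function
is at least the integral of the absolute value of its derivative.

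(1) Let $|\phi|\leq1$ and $|\nabla\phi|\leq1$.
Applying \eqref{brakke} to $1+\phi$ and $1-\phi$, we obtain
\begin{equation}
\|\mu_{t_2}-\mu_{t_1}\|\leq L(t_1)-L(t_2)+\int_{t_1}^{t_2}I_0^{\frac12}dt .
\label{dist}
\end{equation}
Fix $\ell\in S$.
The times at which $L(t)=\ell$ form an interval, and $I_0=0$ almost everywhere on it.
The times in $[t_1,t_2]$ at which $[L(t)]=\ell<L(t)$ form another interval $J$.
There \eqref{basic} gives $I_0\geq\beta(L-\ell)/(9L)$, and hence
\[
-\frac{d}{dt}(L-\ell)^{\frac12}\geq\frac{I_0}{2L(L-\ell)^{1/2}}
\geq\frac{\beta^{1/2}}{6L(0)^{3/2}}\,I_0^{\frac12}.
\]
Since $\sqrt a-\sqrt b\leq\sqrt{a-b}$ for $a\geq b\geq0$, it follows that
\[
\int_JI_0^{\frac12}dt\leq6\beta^{-\frac12}L(0)^{\frac32}\bigl(L(t_1)-L(t_2)\bigr)^{\frac12}.
\]
We sum over the finite set $S$ and insert the result into \eqref{dist}.

(2) Since $S$ is finite and $L$ is non-increasing, $[L(t)]=[L_\infty]$ for large $t$.
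If $[L_\infty]<L_\infty$, or if $L_\infty=0$ and $L$ never vanishes,
then \eqref{basic} bounds $-\frac d{dt}L^2$ below by a positive constant for almost all large $t$.
This is impossible.

(3) Put $y=L^2-L_\infty^2$.
For large $t$ the minimum in \eqref{basic} equals $y/L^2$.
As long as $y>0$, we thus have
\[
\frac d{dt}\bigl(y+L_\infty^2\log y\bigr)=\frac{L^2}{y}\frac{dy}{dt}\leq-2\beta
\]
almost everywhere. Therefore $y\leq Ce^{-2\lambda t}$.
By (1), $\mu_t$ is a Cauchy family, and its limit satisfies the stated estimate.

(4) Since $I_0$ is integrable in time, there are times $t_j\to\infty$ with $I_0(t_j)\to0$.
By \eqref{fv}, the corresponding networks are integral varifolds
whose first variations in $M\setminus P$ tend to zero.
By Allard's compactness theorem \cite{Al}, $\mu_\infty$ is the weight of a stationary integral varifold in $M\setminus P$.
In dimension one, such a varifold is a locally finite union of segments \cite{AA}.

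For $p\in P$ and small $r$, apply \eqref{fv} to the field $\chi(x)(x-p)/\max\{r,|x-p|\}$,
where $\chi$ is a fixed cut-off function equal to $1$ near $p$.
This gives $\mu_{t_j}(B_r(p))\leq r(I_0(t_j)^{1/2}+CL(0))$.
Hence $\mu_\infty(\{p\})=0$.
\end{proof}

\begin{rem}
The value $\beta=\pi^2$ in case (H) is optimal.
Let $P=\{0,a\}$ with $a>0$, and start from the graph of $\sin(\pi x/a)$ over $[0,a]$.
The solution is the graph of a function $w(x,t)$, which stays concave by the maximum principle.
Hence $w_t=w_{xx}/(1+w_x^2)\geq w_{xx}$, and $w\geq e^{-\pi^2t/a^2}\sin(\pi x/a)$.
Here $L_\infty=a$, so neither exponent in (3) can be increased.
\end{rem}

\subsection{Smooth flows}

We now take the setting of \cite{MNPS}.
Let $\Omega\subset\C$ be a bounded, smooth, strictly convex domain, and let $P\subset\partial\Omega$.
A {\it smooth global solution} is a family of connected, embedded, regular networks $f(\cdot,t)$, $t\geq0$,
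with a fixed graph $G$, which solves \eqref{flow}.
Its ends are fixed at the points of $P$, and the rest of the network lies in $\Omega$.
Each edge has a parametrization which is smooth on $[0,1]\times[0,\infty)$.
The lengths of the edges may tend to zero as $t\to\infty$.
For a cycle $\Gamma$, let
\[
A(\Gamma)=\frac12\int_\Gamma\operatorname{Im}(\bar f\,df)
\]
be the signed area it encloses. It is non-zero because $f$ is an embedding.

\begin{thm}\label{smooth}
A smooth global solution has the following properties.
\begin{itemize}
\item[{\rm (1)}] The network is untwisted at all times, with the same $\epsilon_e$.
The numbers $Z$ and $A(\Gamma)$ do not depend on $t$.
Moreover $L_\infty=|Z|>0$, and
\[
0\leq L(t)^2-|Z|^2\leq\bigl(L(0)^2-|Z|^2\bigr)\exp\Bigl(-\frac{2\pi^2t}{L(0)^2}\Bigr).
\]
\item[{\rm (2)}] With $\lambda=\pi^2/|Z|^2$, we have $I_0(t)\leq Ce^{-2\lambda t}$.
\item[{\rm (3)}] Each vertex $v$ converges to a point $x_v$.
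Each edge $e$, parametrized on $[0,1]$ with constant speed, converges in $W^{2,2}$
to the affine map from $x_{e^-}$ to $x_{e^+}$.
The errors are at most $Ce^{-\lambda t}$.
\item[{\rm (4)}] Put $\tau_e=\epsilon_eZ/|Z|$.
Then $(x_v)$ is the only family of points which has the given positions at the ends and satisfies
\begin{equation}
x_{e^+}-x_{e^-}\in[0,\infty)\,\tau_e,\qquad
\frac12\sum_{e\in\Gamma}\operatorname{Im}\bigl(\overline{x_{e^-}}\,x_{e^+}\bigr)=A(\Gamma)
\label{system}
\end{equation}
for all edges $e$ and all cycles $\Gamma$.
\item[{\rm (5)}] The limit has multiplicity one.
Each of its vertices in $\Omega$ is either a triple junction with angles of $120^\circ$,
or a crossing of two segments at $60^\circ$ into which exactly one edge has collapsed.
\end{itemize}
\end{thm}

\begin{proof}
(1) Since $I_0$ is integrable in time, $I_0<\pi^2/9$ at some moment.
The integrals $\int_\Gamma\kappa\,ds$ are continuous in $t$ and lie in $\frac\pi3\Z$.
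By Lemma \ref{untw} they vanish for all $t$, and the network is always untwisted.
The function $u$ can be chosen continuous in $t$, and then the $\epsilon_e$ are constant.
So is $Z$, by \eqref{maxwell}.
The areas obey the von Neumann--Mullins law
$\frac d{dt}A(\Gamma)=-\int_\Gamma\kappa\,ds=0$.
Finally, Theorem \ref{sharp} gives
\[
\frac d{dt}\bigl(L^2-|Z|^2\bigr)=-2I_0\leq-\frac{2\pi^2}{L^2}\bigl(L^2-|Z|^2\bigr).
\]
If $Z=0$, then $L^2$ would become negative in finite time.
The estimate follows from $L\leq L(0)$.

(2) Write $\partial_tf=\kappa\,i\tau+\zeta\tau$. Then
\[
\partial_t\tau=(\kappa'+\zeta\kappa)\,i\tau,\qquad
\partial_t\kappa=\kappa''+\zeta\kappa'+\kappa^3,\qquad
\partial_t(ds)=(\zeta'-\kappa^2)\,ds .
\]
Put $E=\int_G\kappa^2ds$, $D=\int_G(\kappa')^2ds$ and $K=\max|\kappa|$.
At the ends $\kappa=\zeta=0$.
At a junction with velocity $w$ and outgoing tangents $\tau_1,\tau_2,\tau_3$,
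we have $\kappa_j=w\cdot i\tau_j$ and $\zeta_j=w\cdot\tau_j$.
Hence
\begin{equation}
\sum_j\kappa_j=0,\qquad
\zeta_j^2\leq|w|^2=\frac23\sum_k\kappa_k^2\leq2K^2 .
\label{junction}
\end{equation}
Thus Theorem \ref{interp} applies at every time.
Since the angles are fixed, $\kappa_j'+\zeta_j\kappa_j$ does not depend on $j$.
It follows that $\sum_j\kappa_j\kappa_j'=-\sum_j\zeta_j\kappa_j^2$, and therefore
\begin{align*}
\frac{dE}{dt}
&=-2D+\int_G\kappa^4ds-\sum_{\text{junctions}}\sum_j\bigl(2\kappa_j\kappa_j'+\zeta_j\kappa_j^2\bigr)\\
&=-2D+\int_G\kappa^4ds+\sum_{\text{junctions}}\sum_j\zeta_j\kappa_j^2 .
\end{align*}
Using \eqref{junction} and both inequalities of Theorem \ref{interp}, we find
\begin{align*}
L^3\frac{dE}{dt}
&\leq-2I_1+(LK)^2I_0+C(LK)^3\\
&\leq-2I_1+C\bigl(I_0^{\frac32}I_1^{\frac12}+I_0^{\frac34}I_1^{\frac34}\bigr)
\leq-\bigl\{2-C\bigl(I_0+I_0^{\frac12}\bigr)\bigr\}I_1 ,
\end{align*}
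where $C$ depends only on $G$.
As $I_0\leq L(0)E$, there is $\delta>0$ such that $dE/dt\leq-D$ whenever $E\leq\delta$.
Since $E$ is integrable, $E(T)<\delta$ for some $T$, and then
\begin{equation}
\frac{dE}{dt}\leq-D\quad\text{for all }t\geq T .
\label{mono}
\end{equation}
For $t\geq T+1$, Theorem \ref{weak} now gives
\[
E(t)\leq\int_{t-1}^tE\,dt\leq L(t-1)-L_\infty\leq Ce^{-2\lambda t}.
\]

(3) Theorem \ref{interp} implies $K^2\leq CD$.
By \eqref{mono},
\[
\int_t^{t+1}K\,dt\leq CE(t)^{\frac12}\leq Ce^{-\lambda t}\quad\text{for }t\geq T.
\]
Together with \eqref{junction}, this shows that $f(v,t)$ has a limit $x_v$,
and that $|f(v,t)-x_v|\leq Ce^{-\lambda t}$.
By \eqref{crude}, on the edge $e$ we have
\[
|\tau-\tau_e|=\Bigl|u-\frac Z{|Z|}\Bigr|\leq I_0^{\frac12}+I_{-1}\leq Ce^{-\lambda t}.
\]
Integrating over $e$, we get $x_{e^+}-x_{e^-}=L_e(t)\tau_e+O(e^{-\lambda t})$.
Hence $L_e(t)$ converges at the same rate to some $\ell_e\geq0$, and $x_{e^+}-x_{e^-}=\ell_e\tau_e$.
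The first two derivatives of the constant speed parametrization are $L_e\tau$ and $L_e^2\vk$,
so the claim follows from (2).

(4) The limit satisfies \eqref{system} by (1) and (3).
Let $(\tilde x_v)$ be another solution, with edge lengths $\tilde\ell_e$, and put $w_v=\tilde x_v-x_v$.
We use an argument of Minkowski type, as for power diagrams with prescribed areas (cf.\ \cite{AHA}).
Since $w_{e^+}-w_{e^-}$ is parallel to $\tau_e$, we may define
\[
\eta_e=w_{e^-}\cdot i\tau_e=w_{e^+}\cdot i\tau_e .
\]
This number changes sign when $e$ is reversed.
Its sum over the outgoing edges vanishes at every vertex,
because $\sum\tau_e=0$ at a junction and $w=0$ at an end.
Thus $\eta$ is a circulation on $G$, that is, a real linear combination of cycles.

For $0\leq\theta\leq1$, the polygon with vertices $x_v+\theta w_v$ along a cycle $\Gamma$
has sides $((1-\theta)\ell_e+\theta\tilde\ell_e)\tau_e$.
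The derivative of its area with respect to $\theta$ is
$-\sum_{e\in\Gamma}((1-\theta)\ell_e+\theta\tilde\ell_e)\eta_e$.
The areas at $\theta=0$ and $\theta=1$ agree, so
$\sum_{e\in\Gamma}(\ell_e+\tilde\ell_e)\eta_e=0$ for every $\Gamma$.
Taking the linear combination which represents $\eta$, we obtain
\[
\sum_e(\ell_e+\tilde\ell_e)\eta_e^2=0 .
\]
Hence $\ell_e=0$ wherever $\eta_e\neq0$.
The support of a non-zero circulation contains a cycle, and this cycle would have $A(\Gamma)=0$.
Therefore $\eta=0$.
At each junction $w_v$ is then orthogonal to three vectors which span the plane, and so $w=0$.

(5) Adding $\partial\Omega$ to the network gives a connected plane graph in which all vertices have order three.
It has no bridge.
Indeed, a bridge $e$ would cut off a set $W$ of junctions from all the ends,
and \eqref{div} with $g$ the indicator function of $W$ would give $\epsilon_e=0$.
Hence each face $F\subset\Omega$ is bounded by a simple closed curve,
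and the two sides of an edge belong to different faces.

Orient $\partial F$ counterclockwise.
Its exterior angles are $\pi/3$ at junctions and lie in $[0,\pi]$ at points of $P$.
Its total turning is $2\pi$.
By (3), it converges to a closed curve made of segments and arcs of $\partial\Omega$,
whose tangent angle is non-decreasing with total increase $2\pi$.
Such a curve either lies on a line, or runs once around a compact convex set $K_F$ with non-empty interior.
The first alternative is excluded by the strict convexity of $\Omega$ if $\partial F$ contains an arc of $\partial\Omega$,
and by the conservation of area otherwise.
The winding numbers of $\partial F$ converge at every point off the limit curve.
Therefore the sets $K_F$ have disjoint interiors.

Let $x$ be an interior point of the limit of an edge with $\ell_e>0$.
The sets $K_F$ and $K_{F'}$ on the two sides of this edge cover a neighborhood of $x$,
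so no other $K_{F''}$ contains $x$.
The limits of $\partial F$ and $\partial F'$ each pass through $x$ only once.
Hence $x$ is the limit of just one point of $G$, and the multiplicity is one.

Suppose that two adjacent edges collapse to a point of $\Omega$.
They lie on a common face $F$, and they contain three distinct junctions because no cycle collapses.
Then $K_F$ has an exterior angle of at least $\pi$, which is impossible.
So a limit vertex in $\Omega$ comes from a single junction, or from a single collapsed edge $e$.
In the second case the four neighboring edges leave it in the directions $\pm e^{\pm i\pi/3}\tau_e$.
In both cases the adjacent sets $K_F$ cover a neighborhood of the vertex,
and as before no other part of $G$ converges to it.
\end{proof}

The crossing in (5) does occur, in the example of \cite[Theorem 6.1]{PP1}.
Theorem \ref{smooth} also applies to a flow with finitely many singular times, after the last of them.
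When there are infinitely many, Theorem \ref{weak} gives convergence at the rate $\pi^2/L_\infty^2$,
but we make no claim about the multiplicity of the limit.

All data in \eqref{system} can be read off at $t=0$.
We thus obtain a test for the formation of singularities.

\begin{cor}
Consider a connected, embedded, regular initial network in $\Omega$ with ends on $\partial\Omega$.
If $\int_\Gamma\kappa\,ds\neq0$ for some cycle $\Gamma$, then the flow cannot remain smooth for all time.
The same is true if all these integrals vanish, but $Z=0$ or \eqref{system} has no solution with the given ends.
\end{cor}

\end{document}
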